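\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\bA}{\mathbb A}\newcommand{\bD}{\mathbb D}\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bS}{\mathbb S}\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\sB}{\mathscr B}\newcommand{\sG}{\mathscr G}\newcommand{\sT}{\mathscr T}
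\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\fpb}{\ov{\bF}_p}\newcommand{\qlb}{\ov{\bQ}_\ell}
\newcommand{\PV}{\mathbf V}\newcommand{\RP}{\mathbf G}
\newcommand{\mmu}{\boldsymbol\mu}\newcommand{\spe}{\mathrm{sp}}
\newcommand{\cre}{\mathrm{cr}}\newcommand{\ann}{\mathrm{an}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\depth}{depth}\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{On the Moy--Prasad filtration\\ and the ramification of Langlands parameters}
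\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a reductive group over a nonarchimedean local field $F$ of residual characteristic $p$, split over a tamely ramified extension, and let $\pi$ be an irreducible smooth representation of $G(F)$ of depth $r$. We prove that the Fargues--Scholze parameter of $\pi$ has depth at most $r$. If $r>0$, we determine its restriction to the $r$-th ramification group: it is an explicit homomorphism into the dual torus, read off from any unrefined minimal K-type of $\pi$. There is no hypothesis on $p$ or on the characteristic of $F$.

This yields a necessary and sufficient condition for depth preservation. The condition holds whenever the denominator of $r$ is prime to $p$. It holds for all $\pi$ if $p$ is good for $G$ and the character group of the center of $G$ has no $p$-torsion.
\end{abstract}

\tableofcontents

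\section{Introduction}

A $p$-adic group and the Galois group of its base field both carry a filtration indexed by real numbers: the Moy--Prasad filtration and the upper ramification filtration. It has long been expected that the local Langlands correspondence matches the two. For general groups most of the evidence comes from explicit constructions of supercuspidal representations, which are known to be exhaustive only for large $p$. For small $p$ the naive expectation is false. In \cite{Fi}, Fintzen realized the Moy--Prasad filtration quotients of a tame group, for all $p$, as the graded pieces of a single Lie algebra. We show that the same Lie algebra governs the deepest ramification of Langlands parameters, for all irreducible representations and all $p$.

Let $F$ be a nonarchimedean local field with residue field $\bF_q$ of characteristic $p$, and let $I^r$ be the upper ramification subgroups of its inertia group $I$. Let $G$ be a reductive group over $F$ that splits over a tamely ramified extension, and let $\ell\neq p$ be a prime. To every irreducible smooth $\qlb$-representation $\pi$ of $G(F)$, Fargues and Scholze (\cite{FS}) attach a semisimple Langlands parameter $\varphi_\pi$. Its restriction to wild inertia is a homomorphism into the dual group $\wh G(\qlb)$ with finite image, and $\depth(\varphi_\pi)$ is the least $r\geq0$ with $\varphi_\pi(I^{r+})=1$. On the other side, $\depth(\pi)$ is the least $r\geq 0$ such that $\pi$ has a nonzero vector fixed by $G_{x,r+}$ for some point $x$ of the Bruhat--Tits building (\cite{MP1,MP2}).

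\textbf{Results about Langlands parameters.}
For $r>0$ the characters $\chi_X$ of $\PV_{x,r}=G_{x,r}/G_{x,r+}$ are indexed by the vectors $X$ of the dual space $\check\PV_{x,r}$. Suppose that $x$ and $r$ are rational. Over a large, possibly wild, extension of $F$ the point $x$ becomes hyperspecial. Its reductive quotient is then the group $\ov G$ over $\fpb$ with the same absolute root datum as $G$, and $X$ becomes a linear form $\ov X$ on $\Lie(\ov G)$. This form vanishes on the nilradical of some Borel subalgebra, and so assigns a number $c_\nu=\ov X(d\nu(1))\in\fpb$ to every character $\nu$ of the dual torus $\wh T$. The group $I^r/I^{r+}$ is a quotient of the fundamental group of the affine line over $\fpb$ (Proposition \ref{Prop-ram}). Our main result, Theorem \ref{Thm-main}, says the following.

\begin{quote}\itshape
If $\pi$ contains $\chi_X$, then $\varphi_\pi$ is trivial on $I^{r+}$. After conjugation, $\varphi_\pi$ maps $I^r$ into $\wh T$, and $\nu\circ\varphi_\pi|_{I^r}$ is the character of the Artin--Schreier cover $y^p-y=\epsilon c_\nu u$ of the $u$-line.
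\end{quote}
Here $\epsilon$ is a universal sign. The proof uses no construction or classification of representations.

\textbf{An application to depth preservation.}
It follows that
$$\depth(\varphi_\pi)\leq\depth(\pi)$$
for all $\pi$. For $r=\depth(\pi)>0$, equality holds if and only if $\ov X$ is semistable under $\ov G$ (Corollary \ref{Cor-depth}). By the work of Moy and Prasad, $X$ is always semistable under the reductive quotient at $x$. Thus the depth drops precisely when a wild extension destroys semistability. Using the grading of \cite{Fi}, we show in Theorem \ref{Thm-preserve} that this cannot happen if the denominator of $r$ is prime to $p$, or if $p$ is good for $G$ and the character group of the center has no $p$-torsion. In particular, depth is always preserved for symplectic, special orthogonal and unitary groups if $p>2$, for groups of type $G_2,F_4,E_6,E_7$ if $p>3$, and for $E_8$ if $p>5$. For split groups and good $p$, the condition on the center is also necessary (Proposition \ref{Prop-sharp}).

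\textbf{Earlier work.}
Depth preservation is known for tame tori and $\GL_n$ (\cite{Yu}), for inner forms of $\GL_n$ (\cite{ABPS}), and, for the endoscopic parametrization, for quasi-split classical groups with $p$ large (\cite{GV,Oi}). For inner forms of $\SL_n$ the inequality is proved in \cite{ABPS}, and it can be strict. It fails for wildly ramified Weil restrictions (\cite{AP}), so some tameness hypothesis is needed. Parameters for simple supercuspidal and epipelagic representations were predicted in \cite{GR,RY}. A description of $\varphi_\pi|_{I^r}$ by Moy--Prasad types was proposed, under tameness assumptions, by Chen, DeBacker and Tsai (\cite{CDT}).

For the geometrically defined parameters, Genestier and Lafforgue bound the ramification in terms of an integral congruence level when $F$ has positive characteristic (\cite{GL}), and \cite{GHS} gives conditions that force wild ramification in that case. The depth-zero case of our inequality is not new: see \cite{DL}, and \cite{Co,Fu} for finer results in depth zero. Modular functoriality (\cite{Fe}) offers an approach to the parameters of explicitly constructed representations. To our knowledge, neither the sharp inequality nor the restriction to $I^r$ was known for general tame groups and all $p$.

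\textbf{The method.}
An excursion operator creates several modifications of the trivial bundle at one point of the Fargues--Fontaine curve, moves them along loops, and annihilates them. Loops that represent elements of $I^r/I^{r+}$ can be drawn inside a small disc whose radius is determined by $r$. Even in mixed characteristic, the reduction of this disc is an affine line over $\fpb$. We show that the action of the excursion operator on a $\chi_X$-eigenvector can be computed on the reduction. The result depends on $\ov X$, but not on $x$, $r$, $\pi$ or the rational form of $G$, so it can be read off from a principal series representation of depth one.

Several ingredients have well-known antecedents. Ramification is measured by discs as in \cite{De,AS,Sa}. Degenerations of the mixed characteristic affine Grassmannian to the classical one were studied by Bando (\cite{Ba}). We use specialization maps in the form given to them by Heuer and Gleason (see \cite{Gl}), and successive approximation in the style of \cite{KL}. The sheaves on the reduction are relatives of the Kloosterman sheaves of \cite{HNY}.

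\textbf{Structure of the paper.}
Section \ref{sec-filt} treats the two filtrations and states the main theorem. Section \ref{sec-dem} compares Demazure varieties over the disc with those over its reduction. In Section \ref{sec-mod} we trivialize small modifications of the trivial bundle, and this is where the Moy--Prasad filtration enters the geometry. Section \ref{sec-par} proves the main theorem, and Section \ref{sec-depth} contains the applications.

\textbf{Conventions and notation.}
Reductive groups are connected. Let $\varpi$ be a uniformizer of $F$, $C$ a completed algebraic closure of $F$, $\breve F\subset C$ the completed maximal unramified extension, and $C^\flat$ the tilt of $C$. Fix a compatible system $(s^t)_{t\in\bQ}$ in $C^\flat$ with $s^\sharp=\varpi$, and put $\varpi^t=(s^t)^\sharp$. Valuations are normalized by $v(\varpi)=1$ and $v(s)=1$. We write $\bW$ for the ramified Witt vectors of $\cO_F$, so $\bW(R)=R[[\varpi]]$ in positive characteristic. We use the \'etale cohomology of v-sheaves as in \cite{Sch}.

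Let $\sG\supset\sB\supset\sT$ be the split reductive group over $\bZ$ with the absolute root datum of $G$, together with a Borel subgroup and a split maximal torus. Put $\ov G=\sG_{\fpb}$ and $\ov\fg=\Lie(\ov G)$, let $\ov\fn$ be the Lie algebra of the unipotent radical of $\sB_{\fpb}$, and put $H_\nu=d\nu(1)\in\ov\fg$ for $\nu\in X_*(\sT)=X^*(\wh T)$. Fix a nontrivial character $\psi:\bF_p\to\qlb^\times$. Throughout, $x$ is a rational point of the building of $G$ over $F$, and $r$ is a positive rational number.

\section{Moy--Prasad filtration and ramification filtration}\label{sec-filt}

\subsection{Moy--Prasad quotients over large extensions}\label{sec-MP}

For the tame descent of Moy--Prasad filtrations used here, see \cite{KP}. Choose a maximal torus $T$ of $G$, split by a tame Galois extension $E/F$, whose apartment over $E$ contains $x$. Choose an isomorphism $j:(\sG,\sT)_E\to(G,T)_E$ compatible with the identification of root data. Then $x=x_0+\lambda$, where $x_0$ is the hyperspecial point given by $j$ and $\lambda\in X_*(T)\otimes\bQ$.

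For $Y\in\fg(E)$ let $d(Y)=\sup\{t\mid Y\in\fg(E)_{x,t}\}$. Since $E/F$ is tame, there are a basis $(e_i)$ of $\fg(F)$ and rational numbers $w_i$ such that
$$d\Bigl(\sum y_ie_i\Bigr)=\min_i\bigl(v(y_i)+w_i\bigr)\qquad(y_i\in E).$$
We use this formula to define the \emph{depth} $d$ on $\fg(K)$ for every valued field $K\supset F$.

\begin{Lemma}\label{Lemma-chart}
There are an open subgroup $\bG$ of the Berkovich analytification of $G$ and an isomorphism of $F$-analytic spaces $\lg:\bG\to\{Y\in\fg\mid d(Y)>0\}$ with the following properties, in which $d(g)=d(\lg g)$.
\begin{enumerate}[(i)]
\item Let $K\supset E$ be a complete valued field, and let $\tau\in T(K)$ satisfy $v(\chi(\tau))=-\langle\chi,\lambda\rangle$ for all characters $\chi$. Let $Y\in\Lie(\sG)(K)$ have valuation $\geq\delta>0$, and let $g\in\sG(\cO_K)$ be congruent to $1+Y$ modulo valuation $\geq2\delta$. Then $g'=\tau j(g)\tau^{-1}$ lies in $\bG(K)$, and $d(\lg g'-\Ad(\tau)dj(Y))\geq2\delta$.
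\item $d(\lg(gh)-\lg g-\lg h)\geq d(g)+d(h)$.
\item $G_{x,t}=\{g\in\bG(F)\mid d(g)\geq t\}$ for $t>0$, and $\lg$ induces the Moy--Prasad isomorphisms.
\end{enumerate}
\end{Lemma}
\textbf{Proof.}
On the big cell of $G_E$ use the root group coordinates and the functions $\chi-1$, with $\chi$ in a basis of $X^*(T)$. They give an isomorphism $\lg_0$ from an open subset $\bG_E$ onto $\{d>0\}$, whose derivative at $1$ is the identity. For $K$ and $\tau$ as in (i), $\Inn(\tau)\circ j$ identifies $\bG_E(K)$ with the kernel of reduction on $\sG(\cO_K)$. Hence $\bG_E$ is a group, and in coordinates of depth zero its multiplication is a formal group law over $\cO_K$. So (i) and (ii) hold for $\lg_0$, and (iii) holds over $E$. The group $\bG_E$ is generated by its intersections with $T$ and the root groups. As $\Gal(E/F)$ fixes $x$, it descends to $F$.

Choose $c\in\cO_E$ of trace one and set $\lg=\sum_{\sigma\in\Gal(E/F)}\sigma(c\lg_0)$. In coordinates of depth zero, $\lg\circ\lg_0^{-1}$ is given by integral power series whose linear part is the identity. So $\lg$ is an isomorphism with the same properties, and (iii) follows by tame descent. \qed

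Let $\mathfrak I=\{i\mid r-w_i\in\bZ\}$. The $\bF_q$-vector space $\PV_{x,r}$ has the basis $(\varpi^{r-w_i}e_i)_{i\in\mathfrak I}$. For $X\in\check\PV_{x,r}$ we put $\chi_X=\psi\circ\Tr_{\bF_q/\bF_p}\circ X$, a character of $G_{x,r}$.

For any $g_0\in\sG(\cO_{\breve F})$, the isomorphism
\begin{equation}\label{eq-iota}
\iota=\Inn(\lambda(\varpi)^{-1})\circ j\circ\Inn(g_0):\sG_C\to G_C
\end{equation}
identifies $\ov\fg$ with $\fg(C)_{x,0}/\fg(C)_{x,0+}$. This space has the basis $\ov e_i=\varpi^{-w_i}e_i$. Define $\ov X\in\ov\fg^*$ by
$$\ov X(\ov e_i)=X(\varpi^{r-w_i}e_i)\ \text{ for } i\in\mathfrak I,\qquad \ov X(\ov e_i)=0\ \text{ for } i\notin\mathfrak I.$$
Equivalently, lift $X$ to $\fg^*(F)_{x,-r}$, multiply by $\varpi^r$, and reduce.

\begin{Lemma}\label{Lemma-Borel}
We can choose $g_0$ so that $\ov X(\ov\fn)=0$.
\end{Lemma}
\textbf{Proof.}
The form $\ov X$ defines a section of the vector bundle $\ov G\times^{\sB}\ov\fn^*$ on the flag variety. This bundle has the same weights as the tangent bundle, so the degree of its top Chern class is the order of the Weyl group. Hence the section has a zero. \qed

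We fix any such $g_0$.

\subsection{Discs on the Fargues--Fontaine curve}\label{sec-discs}

Let $\Spa(R,R^+)$ be an affinoid perfectoid space over $C^\flat$, and let $\cX_R=\cY_R/\Fr^\bZ$ be its Fargues--Fontaine curve. Put
$$\xi=\varpi-[s],\qquad a=s^{1+r}.$$
For rational $\rho>0$ let $\bD_\rho\subset\cY_R$ be the disc $|\xi|\leq|[s^{1+\rho}]|$. It maps isomorphically onto an open subset of $\cX_R$. For $e$ prime to $p$, the function $[s^{1/e}](1+\xi/[s])^{1/e}$ is an $e$-th root of $\varpi$ on $\bD_\rho$. This makes $\cO(\bD_\rho)$ an algebra over $E\breve F$. Replacing $\lambda(\varpi)$ by $\lambda([s])$ in \eqref{eq-iota}, we extend $\iota$ to an isomorphism between $\sG$ and $G$ over $\bD_\rho$.

Let $S_n=\Spa C^\flat\langle u_1^{1/p^\infty},\dots,u_n^{1/p^\infty}\rangle$, with origin $0$. Over $S_n$ the elements $\xi-[au_i]$ are primitive of degree one. They define $n$ untilts over $\breve F$, that is, a map $S_n\to(\Spd\breve F)^n$. The corresponding divisors, which we call the \emph{legs}, lie in $\bD_r$. At the origin all the untilts equal $C$. Monodromy therefore gives a homomorphism
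$$m_r:\pi_1(S_1,0)\to I .$$

Put $\ov R=R^+/R^{\circ\circ}$. For a variety $Y$ over $\fpb$, let $Y^\natural$ be the v-sheafification of $(R,R^+)\mapsto Y(\ov R)$ on perfectoid spaces over $C^\flat$. An \'etale $\ov R$-scheme lifts uniquely to an \'etale formal $R^+$-scheme, whose generic fiber is \'etale over $\Spa(R,R^+)$. Hence $Y\mapsto Y^\natural$ preserves separated \'etale maps and coverings. A map $\spe:Y'\to Y^\natural$ from a diamond $Y'$ thus gives a pullback $\spe^*$ on \'etale sheaves and their cohomology.

The coordinates $u_i$ define such a map $S_n\to(\bA^n)^\natural$. We write $\gamma\mapsto\ov\gamma$ for the induced map $\pi_1(S_n,0)\to\pi_1(\bA^n,0)$. It is surjective, because the generic fiber of a connected smooth formal scheme is connected.

\subsection{The ramification filtration}

\begin{Prop}\label{Prop-ram}
The image of $m_r$ lies in $I^r$, and there is a surjective homomorphism $\kappa_r:\pi_1(\bA^1,0)\to I^r/I^{r+}$ with $m_r(\gamma)\equiv\kappa_r(\ov\gamma)$ modulo $I^{r+}$.
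\end{Prop}
\textbf{Proof.}
It suffices to prove the corresponding statement for $\Gamma=\Gal(L/\breve F)$, where $L$ is a finite Galois extension with $\Gamma^{r+}=1$. Let $y$ be a uniformizer of $L$ and $P$ its minimal polynomial. By Herbrand's formula (\cite[IV, \S3]{Se}) there is $\delta\in C$ with $v(\delta)>0$ and
$$r=\sum_{\sigma\in\Gamma}\min\bigl(v(\delta),v(\sigma y/y-1)\bigr),\qquad \Gamma^r=\{\sigma\mid v(\sigma y/y-1)\geq v(\delta)\}.$$
The residue class $\vartheta(\sigma)$ of $(\sigma y/y-1)/\delta$ defines an injective homomorphism $\vartheta:\Gamma^r\to\fpb$. Factoring $P$, we see that $Q(t)=\varpi^{-1-r}P(y(1+\delta t))$ has integral coefficients, and that its reduction $\ov Q$ is a nonzero multiple of $\prod_{\sigma\in\Gamma^r}(t-\vartheta(\sigma))$. So $\ov Q$ is additive and separable.

Lift $y$ and $\delta$ to Teichm\"uller elements $\wt y,\wt\delta$ of $\bW(\cO_{C^\flat})$, and lift $Q$ to a polynomial $\wt Q$. Then
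$$P(\wt y(1+\wt\delta t))=[a]\wt Q(t)+\xi P_1(t)$$
for some polynomial $P_1$. Applying $\bW(\cO_{C^\flat})\to\bW(\fpb)$, we find that $P_1$ maps to the constant $P(0)/\varpi$. Let $c\in\fpb^\times$ be the residue class of this constant. In the untilt over $S_1$ the right-hand side equals $[a](\wt Q(t)+[u]P_1(t))$, and the second factor reduces to $\ov Q(t)+cu$.

Let $S'\to S_1$ be the pullback of the connected $\vartheta(\Gamma^r)$-torsor $\ov Q(t)+cu=0$ over $\bA^1$. By Hensel's lemma, $P$ has a root in the untilt of $S'$. The resulting map $S'\to S_1\times_{\Spd\breve F}\Spd L$ sends the point $t=\vartheta(\sigma)$ above the origin to the root $\sigma y$. Hence the image of $m_r(\gamma)$ in $\Gamma$ is the element $\sigma\in\Gamma^r$ with $\vartheta(\sigma)=\ov\gamma\cdot0$, and every $\sigma\in\Gamma^r$ occurs. \qed

\subsection{The main theorem}

For $c\in\fpb$ let $\psi_c$ be the character of $\pi_1(\bA^1,0)$ defined by $\psi$ and the cover $y^p-y=cu$. The map $c\mapsto\psi_c$ is an injective homomorphism.

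\begin{Def}
Let $\varphi_X:\pi_1(\bA^1,0)\to\wh T(\qlb)$ be the homomorphism with $\nu\circ\varphi_X=\psi_{\ov X(H_\nu)}$ for all $\nu\in X^*(\wh T)$.
\end{Def}

\begin{Thm}\label{Thm-main}
Let $G$ be a reductive group over $F$ that splits over a tamely ramified extension, and let $X\in\check\PV_{x,r}$. Let $\pi$ be an irreducible smooth $\qlb$-representation of $G(F)$ whose restriction to $G_{x,r}$ contains $\chi_X$. Then $\varphi_\pi(I^{r+})=1$, and $\varphi_\pi\circ\kappa_r$ is $\wh G(\qlb)$-conjugate to $\varphi_{\epsilon X}$. The sign $\epsilon$ depends only on the orientation conventions for Hecke operators and monodromy.
\end{Thm}

\begin{Rem}
Let $G=\GL_2$, $p=2$ and $r=\frac12$, and let $x$ be the midpoint of an edge. Let $X$ correspond under the trace form to an element of $\fg_{x,-1/2}$ with square $\varpi^{-1}$. Then $\ov X$ has the double eigenvalue $1$, so $\varphi_\pi(I^{1/2})=\{\pm1\}$. For $\SL_2$ the same $X$ gives $\varphi_\pi(I^{1/2})=1$. This is the known drop in depth for $\SL_2$.
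\end{Rem}

The proof occupies the next three sections.

\section{Specialization of Demazure varieties}\label{sec-dem}

Let $O\subset\qlb$ be the ring of integers of a finite extension of $\bQ_\ell$ that contains $\sqrt q$ and the $p$-th roots of unity, and let $\Lambda=O/\ell^N$. Fix dominant cocharacters $\mu_1,\dots,\mu_n$ of $\sT$.

\subsection{Demazure towers}

Let $t$ be a non-zero-divisor in a ring $B$, and let $J(B,t)\subset\sG(B)$ be the preimage of $\sB(B/t)$. For a simple affine reflection $\sigma$, let $P_\sigma(B,t)\subset\sG(B[1/t])$ be the group of $B$-points of the corresponding parahoric group scheme over $\bZ[t]$ (\cite[\S3.9]{BT}, \cite[\S4]{PZ}). An element $\omega$ of length zero in the extended affine Weyl group has a representative in $\sG(\bZ[t^{\pm1}])$, which normalizes $J(B,t)$. If $H$ is one of $\sG(B)$, $P_\sigma(B,t)$ and $\omega J(B,t)$, there is a functorial injection
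$$H/J(B,t)\hookrightarrow Q(B/t),$$
where $Q$ is $\sG/\sB$, $\bP^1$ or a point, respectively. The scheme $Q$ is covered by open affine spaces whose points lie in the image, since they can be lifted using root groups.

Write the translation by $\mu_i$ as a reduced word $\sigma_{i,1}\sigma_{i,2}\cdots\omega_i$. Given non-zero-divisors $z_1,\dots,z_n$ in $B$, list the sets
$$\sG(B),\ P_{\sigma_{i,1}}(B,z_i),\ P_{\sigma_{i,2}}(B,z_i),\ \dots,\ \omega_iJ(B,z_i)\qquad(i=1,\dots,n)$$
in this order as $H_1,\dots,H_M$, and let $J_k$ be the group $J(B,z_i)$ that belongs to $H_k$. If $B$ is a presheaf of rings, let $D(B)$ be the sheafification of
$$H_1\times^{J_1}H_2\times^{J_2}\cdots\times^{J_{M-1}}H_M/J_M .$$
This is a tower of locally trivial fibrations with fibers $Q_k(B/z_i)$, and it depends only on the ideals $z_iB$. Put $f=z_1\cdots z_n$. Multiplication maps $D(B)$ to $\sG(B[1/f])/\sG(B)$.

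\subsection{A local system in characteristic $p$}\label{sec-model}

For algebras $R$ over $\fpb[u_1,\dots,u_n]$ take $B=R[z]$ and $z_i=z-u_i$. We obtain a smooth proper morphism of varieties $\ov h:\ov D\to\bA^n$. A point of $\ov D$ defines a $\ov G$-bundle on $\bP^1$ that is trivialized away from the points $u_i$. Let $\ov U\subset\ov D$ be the open subset on which this bundle is trivial. On $\ov U$ the modification has a unique representative $g\in\ov G(R[z][1/f])$ that is regular and equal to $1$ at infinity. Define $\Res:\ov U\to\ov\fg$ by
$$g=1+\Res\cdot z^{-1}+O(z^{-2}).$$
Let $\cL$ be the rank one $\Lambda$-local system on $\ov U$ defined by $\psi$ and the cover $y^p-y=-\ov X(\Res)$, and let $\cF$ be its extension by zero to $\ov D$. In the fiber $\ov D_0$ over the origin, let $\ov Z$ be the closed locus where the modification is trivial. Then $\ov Z\subset\ov U$, and $\Res=0$ on $\ov Z$. So $y=0$ trivializes $\cF$ on $\ov Z$.

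\begin{Prop}\label{Prop-lisse}
The sheaves $R^k\ov h_*\cF$ are local systems on $\bA^n$.
\end{Prop}
\textbf{Proof.}
Let $\ov D^{(i)}$ be the tower for $\mu_1,\dots,\mu_i$, and let $\cH_i$ be the derived direct image of $\cF$ on $\ov D^{(i)}\times\bA^{n-i}$. Fix a point $y$ of $\ov D^{(i)}$ over an algebraically closed field $\kappa$. By the classification of bundles on $\bP^1$, the bundle defined by $y$ has a trivialization over $\bA^1$ of the form $b\,\mu(z)$, where $\mu\in X_*(\sT)$ and $b\in\ov G(\kappa(z))$ is regular at infinity. This identifies the fiber of $\ov D$ over $y$ with the tower $D'$ for $\mu_{i+1},\dots,\mu_n$. A point of $D'$ lies in $\ov U$ if and only if its modification has a representative $k(z)$ for which $\mu(z)k(z)$ is regular at infinity. After normalizing $k$, we then have $g=b\mu(z)k$.

Let $\alpha$ be a root with $\langle\alpha,\mu\rangle<0$, and let $x_\alpha$ parametrize its root group. The elements $x_\alpha(tz^{-1-\langle\alpha,\mu\rangle})$ act on $D'$ by left multiplication, and they multiply $\mu(z)k$ by $x_\alpha(t/z)$. So they preserve $\ov U$ and add $t\Ad(b(\infty))dx_\alpha(1)$ to $\Res$. It follows that $\cH_i$ vanishes on $\{y\}\times\bA^{n-i}$ unless
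\begin{equation}\label{eq-relevant}
\ov X(\Ad(b(\infty))\fn_\mu)=0,\qquad\text{where }\ \fn_\mu=\bigoplus_{\langle\alpha,\mu\rangle<0}\ov\fg_\alpha .
\end{equation}
Condition \eqref{eq-relevant} defines a closed subset of a partial flag variety, on which $c=\ov X(\Ad(b(\infty))H_\mu)$ is a regular function. Only finitely many pairs $(\fn_\mu,H_\mu)$ exist. Hence under \eqref{eq-relevant} the number $c$ lies in a finite subset of $\fpb$ independent of $i$ and $y$. Choose a separable additive polynomial $Q$ such that the isogeny $Q:\bA^1\to\bA^1$ trivializes $\psi_c$ for all $c$ in this set.

The substitution $z\mapsto z-u$ also acts on $D'$, and it translates $u_{i+1},\dots,u_n$ by $u$. We have
$$\mu(z)k(z-u)=\mu\Bigl(\frac z{z-u}\Bigr)\cdot(\mu k)(z-u).$$
So the substitution preserves $\ov U$ and adds $cu$ to $\ov X(\Res)$. Let $\cH_i'$ be the pullback of $\cH_i$ by $Q$ in each of the last $n-i$ coordinates. We have shown that $\cH'_i$ is constant on the diagonal line of $\{y\}\times\bA^{n-i}$, for every $y$.

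We claim that $\cH_i'$ is a pullback from $\ov D^{(i)}$. This is trivial for $i=n$. If it holds for $i+1$, then by proper base change $\cH'_i$ is the pullback of a complex $\cH$ on $\ov D^{(i)}\times\bA^1$, where $\bA^1$ is the first of the $n-i$ factors. By the previous paragraph, $\cH$ is constant on the geometric fibers of the projection $\mathrm{pr}$ to $\ov D^{(i)}$. So $\cH\to\mathrm{pr}^!R\mathrm{pr}_!\cH$ is an isomorphism, which proves the claim. For $i=0$ it says that $R\ov h_*\cF$ is constant on a finite \'etale cover of $\bA^n$. \qed

\subsection{The specialization map}

For $\Spa(R,R^+)$ over $S_n$, let $B^+$ be the completion of $\cO(\cY_R)$ along the sum of the legs, and put
$$A=\bW(R^+)[z]/(\xi-[a]z),\qquad z_i=z-[u_i].$$
Then $A/z_i$ is the ring $R_i^+$ of integral elements of the $i$-th untilt $R_i$. The $z_i$ are non-zero-divisors in $A$, because $\xi-[au_i]$ is one in $\bW(R^+)$. We have ring homomorphisms
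$$B^+\longleftarrow A\longrightarrow\ov R[z],$$
the first given by $z\mapsto\xi/[a]$, and $B^+/z_i=R_i$.

Let $h:D\to S_n$ be the v-sheaf $D(B^+)$. It is an iterated flag bundle, proper over $S_n$, as in \cite[VI.5]{FS}. Multiplication is a proper map $m:D\to\Gr$ to the Beilinson--Drinfeld Grassmannian of $\sG$ over $S_n$. Let $D_0$ be the fiber of $D$ over the origin, and let $Z\subset D_0$ be the preimage of the trivial modification. Neither depends on $r$.

\begin{Lemma}\label{Lemma-sp}
The map $D(A)\to D(B^+)$ is an isomorphism, so that $A\to\ov R[z]$ induces a map $\spe:D\to\ov D^\natural$. It sends $Z$ into $\ov Z^\natural$. The map $D\to S_n\times_{(\bA^n)^\natural}\ov D^\natural$ is a composition of maps that are, v-locally on the target, relative open unit polydiscs over an untilt.

The same holds over any affinoid perfectoid base over $C^\flat$ if all $u_i$ are zero and $a$ is an arbitrary pseudo-uniformizer.
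\end{Lemma}
\textbf{Proof.}
We argue step by step along the tower. Since $Q_k$ is projective, $Q_k(R_i^+)\to Q_k(R_i)$ becomes bijective after sheafification. This gives the first claim. A point of $Q_k(\ov R)$ lies locally in one of the open affine spaces, and there it lifts to $R_i^+$. Its lifts differ by topologically nilpotent vectors, which gives the third claim. Finally, suppose that all $u_i$ vanish. Since $A/z\to B^+/z$ is injective, an element of $A[1/z]$ that maps into $B^+$ lies in $A$. This gives the second claim. \qed

In particular $\spe^*\cF$ is trivialized on $Z$. So a class $c\in H^k_Z(D_0,\Lambda)$ defines a class $c_r\in H^k(D_0,\spe^*\cF)$. Likewise a linear form $b$ on $H^k(Z,\Lambda)$ defines, by restriction to $Z$, a linear form $b_r$ on $H^k(D_0,\spe^*\cF)$. The subscript records that $\spe$ depends on $r$.

\begin{Prop}\label{Prop-classes}
There are a class $\ov c\in H^k(\ov D_0,\cF)$ and a linear form $\ov b$ on $H^k(\ov D_0,\cF)$, both independent of $r$, such that $c_r=\spe^*\ov c$ and $\ov b=b_r\circ\spe^*$.
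\end{Prop}
\textbf{Proof.}
Given two values of $r$, let $S'$ be a perfectoid annulus over $C^\flat$ with coordinate $a$ that contains the two points $a=s^{1+r}$. We get a map $\spe:D_0\times S'\to\ov D_0^\natural$.

Let $Y\subset\ov U\cap\ov D_0$ be open, and let $]Y[$ be its tube in the analytification of $\ov D_0\otimes_{\fpb}C^\flat$. Open polydiscs are acyclic, so Lemma \ref{Lemma-sp} gives the first of the isomorphisms
$$R\Gamma(\spe^{-1}(Y),\cL)\xleftarrow{\ \sim\ }R\Gamma(Y^\natural\times S',\cL)\xrightarrow{\ \sim\ }R\Gamma(\,]Y[\,\times S',\cL).$$
The second follows in the same way, with $R^+[z]$ in place of $A$. Both also hold with $S'$ replaced by one of its $C^\flat$-points. In that case the three complexes agree with $R\Gamma(Y,\cL)$ via pullback, because a smooth formal scheme has trivial nearby cycles (\cite[\S5]{Be}, \cite[\S3.5]{Hu}).

Apply this to $Y=\ov U\cap\ov D_0$ and to the complement of $\ov Z$ in it. For each $r$ we find that
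$$\spe^*:H^k_{\ov Z}(\ov D_0,\cF)\to H^k_{Z'}(D_0,\spe^*\cF)$$
is bijective, where $Z'\supset Z$ is the complement of $\spe^{-1}(\ov D_0-\ov Z)$. Let $\ov c$ be the class obtained from the preimage of $c$ by forgetting supports.

If $Y'$ is quasi-compact and quasi-separated over $C^\flat$, then the direct images on $S'$ of a local system pulled back from $Y'$ to $Y'\times S'$ are constant, by base change. As $S'$ is connected, a class on $Y'\times S'$ has the same restriction at any two $C^\flat$-points of $S'$. The same is true for the relative cohomology of a pair. The class $c$ is defined over all of $S'$, so applying this to the pair of tubes shows that $\ov c$ is independent of $r$. Applying it to $Y'=Z$ shows that $\spe^*:H^k(\ov Z,\Lambda)\to H^k(Z,\Lambda)$ is independent of $r$, and hence so is $b_r\circ\spe^*$. \qed

\section{Small modifications of the trivial bundle}\label{sec-mod}

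Through $\iota$ and Beauville--Laszlo gluing, a point of $D$ defines a modification of the trivial $G$-bundle on the Fargues--Fontaine curve. We study these bundles over the open subset $U=\spe^{-1}(\ov U)$.

\subsection{An additive Cousin problem}

Let $K\supset C^\flat$ be an algebraically closed perfectoid field with real valuation $v$ and residue field $\kappa$. For a rank one point $y$ of $\cY_K$, normalize its valuation by $v_y(\varpi)=1$ and put $t(y)=v_y([s])$. Then $v_y([c])=t(y)v(c)$ for $c\in K$. For a compact interval $J$ with positive rational endpoints, the ring $B_J$ of functions on the annulus $t\in J$ is the completion of $\bW(\cO_K)[1/\varpi[s]]$ for the Gauss valuations
$$v_t\Bigl(\sum[c_i]\varpi^i\Bigr)=\min_i\bigl(i+t\,v(c_i)\bigr),\qquad t\in J.$$
We have $v_y\geq v_{t(y)}$ on $B_J$, and $v_t\circ\Fr=v_{qt}$.

Fix rational numbers $t_0<1<t_1$ with $t_1=qt_0$. The curve $\cX_K$ arises from the annulus $t\in[t_0,t_1]$ by gluing its ends along $\Fr$. Let $\bE_\rho\subset\cX_K$ be the image of the part of this annulus where $|\xi|\geq|[s^{1+\rho}]|$. Then $\cX_K=\bD_\rho\cup\bE_\rho$ is an open cover, and the intersection is the circle $\bS_\rho$ on which equality holds. We write $v_\bD$, $v_\bE$ and $v_\bS$ for the infimum of the $v_y$ over these sets.

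\begin{Lemma}\label{Lemma-rings}
\begin{enumerate}[(i)]
\item Every $b\in\cO(\bS_\rho)$ is a convergent sum of monomials $[c]\xi^k$, $k\in\bZ$, that satisfy $v_\bS([c]\xi^k)\geq v_\bS(b)$.
\item For $b\in B_{[t_0,t_0]}$ there is $b'\in B_{[t_0,t_1]}$ with $\Fr(b')-b'=b$ and $v_t(b')\geq v_{t_0}(b)$ for all $t\in[t_0,t_1]$.
\end{enumerate}
\end{Lemma}
\textbf{Proof.}
(i) The $[s]$-adic completion of $\bW(\cO_K)[\zeta^{\pm1}]/(\xi-[s^{1+\rho}]\zeta)$ is a ring of definition. It has no $[s]$-torsion, since $([s],\varpi)$ is a regular sequence in $\bW(\cO_K)$, and its quotient by $[s]$ is $(\cO_K/s)[\zeta^{\pm1}]$. So every nonzero $b$ is $[c]$ times an element with nonzero image in the domain $\kappa[\zeta^{\pm1}]$. The valuation $b\mapsto v(c)$ is multiplicative and defines the topology, hence equals $v_\bS$. Successive approximation modulo $[s]$ gives the claim.

(ii) By the same kind of expansion it suffices to treat $b=[c]\varpi^i$. If $v(c)>0$, take $b'=-\sum_{k\geq0}\Fr^k(b)$. If $v(c)\leq0$, take $b'=[c^{1/q}]\varpi^iy$, where $y\in\bW(\cO_K)$ solves $\Fr(y)-[c^{1/q-1}]y=1$. Such a $y$ exists by $\varpi$-adic approximation, as $K$ is algebraically closed. Then $v_t(b')\geq i+tv(c)/q\geq i+t_0v(c)$. \qed

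\begin{Lemma}\label{Lemma-Cousin}
Let $b\in\cO(\bS_\rho)$ with $v_\bS(b)\geq\delta$, where $\delta$ is a real number. There are $b^+\in\cO(\bD_\rho)$ and $b^-\in\cO(\bE_\rho)$ with
$$v_\bD(b^+)\geq\delta,\quad v_\bE(b^-)\geq\delta,\quad v_\bS(b-b^+-b^-)\geq\delta+\rho,\quad v_{t_1}(b^-)\geq\delta+\rho .$$
Suppose that $b=[cs^{1+w}]\xi^{-1}$ with $c\in\cO_K^\times\cup\{0\}$ and $w=\delta+\rho\in\bQ$. If $w\notin\bZ$, we can arrange that $v_{t_1}(b^-)>w$. If $w\in\bZ$, we can arrange that $v_{t_1}(b^--[\eta]\varpi^w)>w$ for some $\eta\in\cO_K$ with $\eta^q-\eta=-c$.
\end{Lemma}
\textbf{Proof.}
By Lemma \ref{Lemma-rings}(i) we may assume that $b=[c']\xi^{-k}$ and $\delta=v_\bS(b)$. If $k\leq0$, take $b^+=b$ and $b^-=0$. Let $k\geq1$, and put
$$w=v(c')-k=\delta+k\rho,\qquad e=\lceil w\rceil,\qquad b_1=b\cdot(\varpi/[s])^e .$$
Then $v_\bS(b-b_1)\geq\delta+\rho$. At a point $y$ with $t=t(y)\neq1$ we have $v_y(\xi)=\min(1,t)$, so
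\begin{equation}\label{eq-slopes}
v_y(b_1)=\begin{cases}w+(1-t)(e-w)&\text{if }t<1,\\ w+(t-1)(w+k-e)&\text{if }t>1.\end{cases}
\end{equation}
Both values are at least $w$. The second is always larger than $w$, and so is the first if $w\notin\bZ$. At points of $\bE_\rho$ with $t=1$ we have $v_y(b_1)\geq\delta$.

By Lemma \ref{Lemma-rings}(ii) there is $b_2\in B_{[t_0,t_1]}$ with $\Fr(b_2)-b_2=b_1-\Fr(b_1)$ on the circle $t=t_0$ and with $v_t(b_2)\geq w$ for all $t$. Then $b^-=b_1+b_2$ is a function on $\bE_\rho$, and the four inequalities hold with $b^+=0$.

Now let $k=1$. By \eqref{eq-slopes}, $v_{t_1}(b_1)>w$. If $w\notin\bZ$, then also $v_{t_1}(b_2)>w$. If $w\in\bZ$, then $b_1=[c]\varpi^w[s]/(\varpi-[s])$, and so $v_{t_0}(b_1-\Fr(b_1)+[c]\varpi^w)>w$. In this case we can take $b_2=[\eta]\varpi^w+b_3$ with $v_t(b_3)>w$ for all $t$. \qed

\subsection{The torsor of trivializations}

Write $\Res=\sum\Res_i\ov e_i$. Let $\ov U'\to\ov U$ be the $\PV_{x,r}$-torsor defined by
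$$\eta_i^q-\eta_i=-\Res_i\qquad(i\in\mathfrak I),$$
and let $U'\to U$ be its pullback. The pushout of $\ov U'$ by $\Tr_{\bF_q/\bF_p}\circ X$ is the cover $y^p-y=-\ov X(\Res)$. Hence $\cL$ is the local system associated with $\ov U'$ and $\chi_X$.

A trivialization of a modification of the trivial bundle is a map $\sigma$ from the complement of the legs in the curve to $G$. Over $K$, we say that $\sigma$ \emph{matches} $\eta\in\kappa^{\mathfrak I}$ if, at the Gauss point $v_{t_1}$,
\begin{equation}\label{eq-match}
\sigma\in\bG\qquad\text{and}\qquad d\Bigl(\lg\sigma-\sum_{i\in\mathfrak I}[\wt\eta_i]\varpi^{r-w_i}e_i\Bigr)>r .
\end{equation}
Here the $\wt\eta_i\in\cO_K$ are lifts of the $\eta_i$, and their choice is irrelevant.

\begin{Lemma}\label{Lemma-trivial}
The $G$-bundle defined by a point $y\in U(K,\cO_K)$ has a trivialization that matches a point $\eta$ of $U'$ above $y$.
\end{Lemma}
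\textbf{Proof.}
The rings $A/z_i$ are valuation rings, so the modification is represented by some $g\in\sG(A[1/f])$. The group $\sG(\kappa[z])$ is generated by $\sT(\kappa)$ and the root groups, as $\kappa[z]$ is Euclidean. Hence $\sG(A)\to\sG(\kappa[z])$ is surjective. Multiplying $g$ on the right by an element of $\sG(A)$, we may therefore assume that its reduction is $1+\Res\cdot z^{-1}+O(z^{-2})$ at infinity.

Let $\rho=r-\delta$ for a small rational $\delta>0$. On $\bS_\rho$, the functions $z$ and $z_i$ have constant valuation $-\delta$. Suppose that the reduction of $b\in A[1/zf]$ is $O(z^{-2})$ at infinity. We claim that $v_\bS(b)\geq2\delta$ for small $\delta$. Indeed, we can write $b=(b_1+[c]b_2)/(zf)^k$, where $b_1,b_2\in\bW(\cO_K)[z]$, $\deg b_1\leq k(n+1)-2$ and $v(c)>0$. Then $v_\bS(b)\geq\min(2\delta,v(c)-\delta\deg b_2)$.

Apply the claim to the matrix entries of $g$ in a faithful representation of $\sG$. It shows that $g\equiv1+Yz^{-1}$ modulo valuation $\geq2\delta$ on $\bS_\rho$, where $Y\in\Lie(\sG)(\bW(\cO_K))$ lifts $\Res$. Consider the matrix of $d\iota$ with respect to a Chevalley basis and the basis $([s^{-w_i}]e_i)$. Its entries are sums of functions $c[s^t]$ with $c\in E\breve F$ and $v(c)+t\geq0$. On $\bD_\rho$ these are constant modulo functions of positive valuation, and the constants can be read off at $\xi=0$. So Lemma \ref{Lemma-chart}(i) gives, on $\bS_\rho$,
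\begin{equation}\label{eq-lead}
\lg\iota(g)=\sum_i[Y_is^{1+r-w_i}]\xi^{-1}e_i+(\text{terms of depth}\geq\delta')
\end{equation}
for some $\delta'>\delta$, where $Y_i\in\cO_K^\times\cup\{0\}$ lifts $\Res_i$.

Put $g_1=\iota(g)$ and $\delta_1=\delta$. Suppose that $g_k\in\bG(\bS_\rho)$ has depth $\geq\delta_k$. Apply Lemma \ref{Lemma-Cousin} to the coordinates of $\lg g_k$, and then apply $\lg^{-1}$. We obtain $g_k^+\in\bG(\bD_\rho)$ and $g_k^-\in\bG(\bE_\rho)$ of depth $\geq\delta_k$, and $g_k^-$ has depth $\geq\delta_k+\rho$ at $v_{t_1}$. By Lemma \ref{Lemma-chart}(ii),
$$g_{k+1}=(g_k^-)^{-1}g_k(g_k^+)^{-1}$$
has depth at least $\delta_{k+1}=\min(2\delta_k,\delta_k+\rho)$. Since $\delta_k\to\infty$, the products $g^-=g_1^-g_2^-\cdots$ and $g^+=\cdots g_2^+g_1^+$ converge uniformly, and $\iota(g)=g^-g^+$ on $\bS_\rho$. Thus $g^-$ on $\bE_\rho$ and $\iota(g)(g^+)^{-1}$ on $\bD_\rho$ glue to a trivialization $\sigma$.

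At $v_{t_1}$, the factors $g_k^-$ with $k\geq2$ have depth at least $\delta_2+\rho>r$. In constructing $g_1^-$ we treat the two parts of \eqref{eq-lead} separately. The second contributes depth at least $\delta'+\rho>r$. To the first we apply the last part of Lemma \ref{Lemma-Cousin} with $w=r-w_i$. This gives \eqref{eq-match}. \qed

By \cite[III.2.4]{FS}, the fiberwise trivial bundles form an open substack $[*/G(F)]$ of $\Bun_G$. Triviality can be tested at rank one points. So $U$ maps to this substack, and the trivializations form a $G(F)$-torsor $\wt U\to U$.

\begin{Prop}\label{Prop-torsor}
There is a $\PV_{x,r}$-equivariant map $U'\to\wt U/G_{x,r+}$ over $U$. Over $Z$ it sends the section $\eta=0$ to the tautological trivialization $\sigma=1$.
\end{Prop}
\textbf{Proof.}
Let $\Omega\subset\wt U\times_UU'$ be the set of points at whose rank one generalization $\sigma$ matches $\eta$. We show that $\Omega$ is open. Work over an affinoid $\Spa(R,R^+)$ on which the $\eta_i$ lift to $\wt\eta_i\in R^+$, and put $\sigma_0=\lg^{-1}(\sum[\wt\eta_i]\varpi^{r-w_i}e_i)$. Condition \eqref{eq-match} says that $\sigma_0^{-1}\sigma$ maps the Gauss point into the open subgroup $\{d>r\}$ of $\bG$. By the formula for $v_{t_1}$, the Gauss point varies continuously with the point of the Berkovich spectrum of $R$. So $\Omega$ is open.

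By Lemma \ref{Lemma-chart}, if $\sigma$ matches $\eta$ and $g\in G_{x,r}$ has image $\ov g$ in $\PV_{x,r}$, then $\sigma g$ matches $\eta+\ov g$. Moreover, two trivializations that match the same $\eta$ differ by an element of $G_{x,r+}$. Together with Lemma \ref{Lemma-trivial}, this shows that the \'etale map $\Omega/G_{x,r+}\to U'$ is equivariant and bijective on geometric points. It is therefore an isomorphism, and its inverse gives the desired map. Finally, $\sigma=1$ matches $\eta=0$. \qed

\section{Langlands parameters}\label{sec-par}

\subsection{Excursion operators}\label{sec-FS}

We recall what we need from \cite[Chapters VI, VIII.4 and IX]{FS}. For dominant $\mu$, let $d_\mu$ be the dimension of the Schubert cell, and let $\cS_\mu={}^pj_{\mu!}O[d_\mu]$ be the standard perverse sheaf on the local Hecke stack. Under the geometric Satake equivalence it corresponds to a lattice in an irreducible representation of $\wh G$, and all irreducible representations arise in this way. Let $V$ be the external tensor product of the lattices attached to $\mu_1,\dots,\mu_n$. Let $\cre:O\to V$ and $\ann:V\to O$ be invariant under the diagonal $\wh G$, and put
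$$\phi(g_1,\dots,g_n)=\ann\bigl((g_1,\dots,g_n)\cre(1)\bigr).$$
Over $\qlb$, such functions span the regular functions on $\wh G^n$ that are invariant under left and right diagonal translation.

Let $\cS$ be the fusion product of the $\cS_{\mu_i}$ on $\Gr$. It is computed by convolution (\cite[VI.9]{FS}). On the fiber over the origin, $\cre$ and $\ann$ give maps $\mathbf 1\to\cS_0\to\mathbf 1$, where $\mathbf 1$ is the skyscraper sheaf at the trivial modification. The Satake equivalence involves only the rings $B^+$, and for $G$ it is obtained by descent from the split case. So, after transport by $\iota$, these maps are the same for $G$ as for the split group $\sG$ over any finite unramified extension of $F$.

For $\gamma_1,\dots,\gamma_n$ in the wild inertia group, these data define an \emph{excursion operator} on every smooth $O[G(F)]$-module $\Pi$. It is natural in $\Pi$ and compatible with change of scalars. (If $G$ is not split, one uses the representation of $(\wh G\rtimes\Gal(E/F))^n$ induced from $V$. Over $S_n$, its Satake sheaf has $\cS$ as a direct summand.) We use three facts.
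\begin{enumerate}[(F1)]
\item On an irreducible $\qlb$-representation $\pi$, the operator is the scalar $\phi(\varphi_\pi(\gamma_1),\dots,\varphi_\pi(\gamma_n))$ (\cite[IX.4]{FS}).
\item Let $\Pi$ be a $\Lambda$-module, and view it as a sheaf on $\Bun_G$ by extension by zero from $[*/G(F)]$. Let $\cA$ be its pullback to $\Gr$, and let $\cH$ be the degree zero direct image of $\cA\otimes\cS$ on $S_n$. Then $\cH$ is the sheaf associated with a discrete representation of $I^n$ on its stalk $\cH_0$. The operator is the composition
$$\Pi\xrightarrow{\ \cre\ }\cH_0\xrightarrow{\ (\gamma_i)\ }\cH_0\xrightarrow{\ \ann\ }\Pi$$
(\cite[IX.2]{FS} and proper base change).
\item If $G$ is split and $\pi$ is a subquotient of the principal series induced from a character $\chi$ of a split maximal torus, then $\varphi_\pi$ is conjugate on wild inertia to $\varphi_\chi$ (\cite[IX.7]{FS}).
\end{enumerate}

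\subsection{Independence of the excursion operators}

Let $K_\mu$ be the direct image of $\Lambda[d_\mu]$ from the Demazure tower with the single cocharacter $\mu$. The tower is proper, cohomologically smooth and equivariant for the positive loop group. So $K_\mu$ is a universally locally acyclic complex on the local Hecke stack of $\sG$ over $\Spd\cO_{\breve F}$.

\begin{Lemma}\label{Lemma-summand}
There is a nonzero $n_\mu\in O$, independent of $N$ and $r$, and there are morphisms $\cS_\mu\otimes\Lambda\to K_\mu\to\cS_\mu\otimes\Lambda$ over $S_1$ with composition $n_\mu$. Their fibers over the origin do not depend on $r$.
\end{Lemma}
\textbf{Proof.}
Over the residue field, the tower is the perfection of a smooth proper variety, and it surjects onto the Schubert variety of $\mu$ in the perfect affine Grassmannian (\cite{Zh}). After inverting $\ell$, the sheaf $\cS_\mu$ is the intersection complex of this variety (\cite[VI.7]{FS}). By the equivariant decomposition theorem it is a summand of the direct image. Clearing denominators gives the required morphisms over the residue field.

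For two universally locally acyclic complexes on the Hecke stack, the direct image of their internal Hom on the base has locally constant cohomology sheaves and commutes with base change (\cite[VI.6.5--VI.6.7]{FS}). A local system on $\Spd\cO_{\breve F}$ becomes constant on $\Spd\cO_C$. The group $I$ acts trivially on its sections there, since it acts trivially on the special point. So the local system is constant on $\Spd\breve F$, and hence on $S_1$. As $S_1$ is acyclic for constant coefficients, the morphisms over the residue field, over $\Spd C$ and over $S_1$ correspond bijectively, compatibly with composition. \qed

For $\gamma\in\pi_1(S_n,0)$ let $\gamma_1,\dots,\gamma_n\in\pi_1(S_1,0)$ be its projections. Every $n$-tuple arises in this way.

\begin{Prop}\label{Prop-indep}
Let $\pi$ be as in Theorem \ref{Thm-main}. For fixed $\phi$ and $\gamma$, the number
$$\phi\bigl(\varphi_\pi(m_r(\gamma_1)),\dots,\varphi_\pi(m_r(\gamma_n))\bigr)$$
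depends only on $\sG$, on $\ov X\in\ov\fg^*$, and on $\breve F$ with the choices of $\varpi$ and $s$.
\end{Prop}
\textbf{Proof.}
Let $\Pi_O$ be the compact induction of $\chi_X$ from $G_{x,r}$ to $G(F)$ with coefficients in $O$, let $v_0$ be its standard generator, and put $\Pi=\Pi_O\otimes\Lambda$. Put $k=\sum d_{\mu_i}$ and $n_0=\prod n_{\mu_i}$. The complex $Rm_*\Lambda[k]$ is the convolution of the $K_{\mu_i}$. So Lemma \ref{Lemma-summand} gives maps
$$\cS\otimes\Lambda\xrightarrow{\ f_1\ }Rm_*\Lambda[k]\xrightarrow{\ f_2\ }\cS\otimes\Lambda$$
with composition $n_0$. Over the origin, $f_1\circ\cre$ is a class $c\in H^k_Z(D_0,\Lambda)$, and $\ann\circ f_2$ defines a linear form $b$ on $H^k(Z,\Lambda)$. Let $\ov c$ and $\ov b$ be as in Proposition \ref{Prop-classes}.

On $U$, the sheaf $m^*\cA$ is associated with the torsor $\wt U$ and the representation $\Pi$. The group $G_{x,r}$ acts on $v_0$ by $\chi_X$. Hence Proposition \ref{Prop-torsor} gives a map $\spe^*\cL\to m^*\cA|_U$, that is, a map $\spe^*\cF\to m^*\cA$. Over $Z$ it sends $1$ to $v_0$. Using the projection formula and $f_2$, we obtain maps of sheaves on $S_n$
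\begin{equation}\label{eq-compare}
\spe^*R^k\ov h_*\cF\longrightarrow R^kh_*\spe^*\cF\longrightarrow R^kh_*m^*\cA\longrightarrow\cH .
\end{equation}

Consider the stalks at the origin. The class $\ov c$ maps to $c_r$, then to the class obtained from $c\otimes v_0$ by forgetting supports, and finally to $n_0\cre(v_0)$. On the third term, $\ann\circ f_2$ is restriction to $H^k(Z,\Lambda)\otimes\Pi$ followed by $b$. So the composition of \eqref{eq-compare} with $\ann$ is $\ov b(\cdot)v_0$.

By Proposition \ref{Prop-lisse}, the source of \eqref{eq-compare} is a local system on which $\gamma$ acts through $\ov\gamma$. The map on stalks commutes with monodromy. By (F2), the excursion operator $\mathsf S$ for $(m_r(\gamma_i))_i$ therefore satisfies
\begin{equation}\label{eq-formula}
n_0\mathsf Sv_0=\ov b(\ov\gamma\cdot\ov c)\,v_0\quad\text{in }\Pi .
\end{equation}
The scalar $\ov b(\ov\gamma\cdot\ov c)\in O/\ell^N$ and the element $n_0$ depend only on the data listed in the proposition. The module $\Pi_O$ is free over $O$, with $v_0$ as part of a basis. Letting $N$ vary, we conclude that $v_0\in\Pi_O$ is an eigenvector of $\mathsf S$ whose eigenvalue depends only on these data. There is a map $\Pi_O\to\pi$ that is nonzero on $v_0$, so the result follows from (F1). \qed

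\subsection{Proof of Theorem \ref{Thm-main}}

We first show that
\begin{equation}\label{eq-claim}
\varphi_\pi\circ m_r\ \text{ is conjugate to }\ \gamma\mapsto\varphi_{\epsilon X}(\ov\gamma).
\end{equation}

Suppose that $G$ is a split torus. Take $n=2$, $\mu_1=\nu$ and $\mu_2=-\nu$. Then $D=S_2$ and $\ov D=\ov U=\bA^2$, and we may take $f_1$ and $f_2$ to be the identity. The modification is $\nu((z-u_1)/(z-u_2))$, so $\Res=(u_2-u_1)H_\nu$. For $\gamma_2=1$, Equation \eqref{eq-formula} says that $\nu(\varphi_\pi(m_r(\gamma_1)))=\psi_{\epsilon\ov X(H_\nu)}(\ov\gamma_1)$, with a sign $\epsilon$ determined by the conventions. This is \eqref{eq-claim}.

In general, choose a finite unramified extension $F'$ of $F$ over whose residue field $\ov X$ is defined. Let $G'_1$ be the first congruence subgroup of $\sG(\cO_{F'})$. It is the Moy--Prasad subgroup of depth one at the standard hyperspecial point. At this point, with $\iota$ the identity, there is a functional $X'$ of depth one with $\ov{X'}=\ov X$. Since $\ov X(\ov\fn)=0$, the restriction of $\chi_{X'}$ to $\sB(F')\cap G_1'$ extends to a character $\chi$ of $\sB(F')$ that factors through $\sT(F')$. The principal series induced from $\chi$ contains a $\chi_{X'}$-eigenvector supported on $\sB(F')G_1'$. So it has an irreducible subquotient $\pi'$ that contains $\chi_{X'}$. By (F3) and the case of a torus, \eqref{eq-claim} holds for $\pi'$.

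Now apply Proposition \ref{Prop-indep} to $\pi$ and $\pi'$. Taking $\gamma_n=1$, we see that the two homomorphisms in \eqref{eq-claim} give the same values to all conjugation invariant functions on $\wh G^{n-1}$, for all $n$. Both have finite image, and a tuple that generates a finite subgroup has a closed orbit in characteristic zero (\cite{Ri}). Invariant functions separate closed orbits, so \eqref{eq-claim} follows.

It remains to show that $\varphi_\pi(I^{r+})=1$. Otherwise $r'=\depth(\varphi_\pi)$ is a rational number larger than $r$, with $\varphi_\pi(I^{r'})\neq1$ and $\varphi_\pi(I^{r'+})=1$. The representation $\pi$ contains the trivial character of $G_{x,r'}$. By \eqref{eq-claim} for $r'$ and $X=0$, the parameter is trivial on the image of $m_{r'}$. This image surjects onto $I^{r'}/I^{r'+}$ by Proposition \ref{Prop-ram}, a contradiction. The theorem now follows from \eqref{eq-claim} and Proposition \ref{Prop-ram}. \qed

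\section{Semistable vectors and depth preservation}\label{sec-depth}

\subsection{The criterion}

A vector in a representation of a reductive group is \emph{semistable} if the closure of its orbit does not contain zero, and \emph{unstable} otherwise. Let $\RP_x$ be the reductive quotient at $x$, taken over $\fpb$. By \cite{MP1,MP2}, the depth $r$ of an irreducible representation $\pi$ is rational and is attained at a rational point $x$. If $r>0$, then every $X\in\check\PV_{x,r}$ for which $\pi$ contains $\chi_X$ is semistable under $\RP_x$. We call such a pair $(x,X)$ an \emph{unrefined minimal K-type} of $\pi$.

\begin{Cor}\label{Cor-depth}
Let $G$ split over a tamely ramified extension, and let $\pi$ be an irreducible smooth $\qlb$-representation of $G(F)$. Then $\depth(\varphi_\pi)\leq\depth(\pi)$. If $\pi$ has positive depth and $(x,X)$ is an unrefined minimal K-type of $\pi$, then equality holds if and only if $\ov X\in\ov\fg^*$ is semistable under $\ov G$.
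\end{Cor}
\textbf{Proof.}
For the inequality, apply Theorem \ref{Thm-main} with $X=0$ and any rational $r>\depth(\pi)$. Now let $r=\depth(\pi)>0$. By the theorem, $\varphi_\pi(I^r)=1$ if and only if $\ov X$ vanishes on $\Lie(\sB)$. This holds for every choice of $g_0$ in Lemma \ref{Lemma-Borel}. By the Hilbert--Mumford criterion, $\ov X$ is unstable if and only if it vanishes on some Borel subalgebra. \qed

\subsection{Depth preservation}

\begin{Thm}\label{Thm-preserve}
Let $G$ and $\pi$ be as in Corollary \ref{Cor-depth}, and let $\Phi$ be the absolute root system of $G$. Then $\depth(\varphi_\pi)=\depth(\pi)$ in each of the following cases.
\begin{enumerate}[(i)]
\item The denominator of $\depth(\pi)$ is prime to $p$.
\item The prime $p$ is good for $G$, and $X^*(\sT)/\bZ\Phi$ has no $p$-torsion.
\end{enumerate}
\end{Thm}
\textbf{Proof.}
We may assume that $r=\depth(\pi)>0$. Let $(x,X)$ be an unrefined minimal K-type, and suppose that $\varphi_\pi(I^r)=1$. We will show that $X$ is unstable under $\RP_x$, which is a contradiction.

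Give $\ov e_i$ the degree $w_i\in\frac1M\bZ/\bZ$, for a sufficiently divisible integer $M$. This is the grading of \cite[\S4.1]{Fi}. It comes from an action $\theta$ of the group scheme $\mmu_M$ on $\ov G$, which is the product of an action through a maximal torus $\ov T$ modulo the center and the pinned action of tame inertia. The identity component of $\ov G{}^\theta$ is $\RP_x$, and its representation on the part of degree $r$ is $\PV_{x,r}\otimes\fpb$.

Write $\mmu_M=\mmu_{M'}\times\mmu_{p^k}$ with $p\nmid M'$. The second factor acts through $\ov T$. Let $\Delta\subset\ov T$ be the preimage of its image in the adjoint group, and let $H$ be the identity component of the centralizer of $\Delta$. It is a reductive group containing $\ov T$. We first show that $\ov X$ is unstable under $H$.

In case (i), $\Delta$ fixes $\ov X$. So $\ov X$ vanishes on the root spaces outside $\Lie(H)$. By the proof of Lemma \ref{Lemma-Borel}, some $H$-conjugate of $\ov X$ also vanishes on the positive root spaces of $H$, and hence on all positive root spaces of $\ov G$. By Theorem \ref{Thm-main} it then vanishes on $\Lie(\ov T)$. It is therefore unstable under $\ov T\subset H$.

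In case (ii), $\ov X$ is unstable under $\ov G$ by Corollary \ref{Cor-depth}. The center of $\ov G$ is smooth and $\ov X$ vanishes on its Lie algebra, so $\ov X$ comes from the adjoint group. Each simple factor of the adjoint group is either some $\PGL_n$, whose coadjoint representation embeds in $\mathfrak{gl}_n$, or a group for which $p$ is very good, whose adjoint and coadjoint representations agree. In both situations, nilpotent elements have smooth centralizers and are conjugate to their nonzero multiples (\cite[\S2]{Ja}). So the scheme-theoretic stabilizer of the line through $\ov X$ is an extension of $\bG_m$ by a smooth group, and hence is smooth. Its $\fpb$-points lie in Kempf's optimal destabilizing parabolic subgroup $P$ (\cite{Ke}). By smoothness, $\Delta\subset P$ as a subgroup scheme. The orbits of $H$ on $(\ov G/P)^\Delta$ are open, as one sees on tangent spaces. Hence they are closed and contain $\ov T$-fixed points. Thus $P$ contains a maximal torus of $H$. Every maximal torus of $P$ contains an optimal cocharacter, so $\ov X$ is unstable under $H$.

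In both cases, apply Kempf's theorem to $H$, using a length function that is invariant under the finite group $\mmu_{M'}$. The indivisible optimal cocharacters for $\ov X$ form a torsor under a connected unipotent group. The group $\mmu_{M'}$ preserves the line through $\ov X$, so it acts on this torsor. Its order is prime to $p$, so it has a fixed point. This is a cocharacter of $\RP_x$ that destabilizes $X$. \qed

\begin{Rem}
The epipelagic supercuspidal representations of \cite{RY,Fi} arise from stable vectors at points of order $m$ and have depth $1/m$. For tame groups, Theorem \ref{Thm-main} determines their parameters on $I^{1/m}$ for every $p$. These parameters have depth exactly $1/m$ if $p\nmid m$, even when $p$ is bad. In cases where the depth drops, our results do not determine its new value.
\end{Rem}

\begin{Prop}\label{Prop-sharp}
Let $G$ be split and $p$ good for $G$. Then $\depth(\varphi_\pi)=\depth(\pi)$ for all irreducible $\pi$ if and only if $X^*(\sT)/\bZ\Phi$ has no $p$-torsion.
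\end{Prop}
\textbf{Proof.}
One direction is Theorem \ref{Thm-preserve}(ii). For the other, let $y\neq0$ lie in the kernel of $\bZ\Phi\otimes\bF_p\to X^*(\sT)\otimes\bF_p$. Then $y$ pairs to zero with all coroots. As $p$ is good, its component in a simple factor of the adjoint group vanishes unless the factor is $\PGL_n$ with $p\mid n$. In such a factor it is a scalar matrix $c\in\bF_p$ in $\mathfrak{pgl}_n^*=\mathfrak{sl}_n$.

In each factor of the latter kind, choose a block diagonal matrix $Y$ whose $p\times p$ blocks are the companion matrix of $t^p-\varpi$. Take the point of the building given by the lattice chain $(Y^i\cO_F^n)_{i\in\bZ}$, and the functional $[c]Y^{-1}$. In the other factors take any rational point and the zero functional. This defines $x$ and $X\in\check\PV_{x,1/p}$, since $\PV_{x,1/p}$ is a sum of root spaces and so is the same for $G$ and its adjoint group.

We have $(\varpi^{1/p}Y^{-1})^p=1$. So for the adjoint group, a conjugate of $\ov X$ that vanishes on $\ov\fn$ restricts to $y$ on the Lie algebra of the torus. Since $y\neq0$, the vector $X$ is semistable under $\RP_x$, and every irreducible $\pi$ that contains $\chi_X$ has depth $1/p$. For $G$ itself the restriction is the image of $y$, which is zero. Hence $\varphi_\pi(I^{1/p})=1$ by Theorem \ref{Thm-main}. \qed

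\end{document}
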